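\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bW}{\overline{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}

\begin{document}
\title{On Finite Time Singularity of Stretching Equations with Incompressible Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\p_tU+u\cdot\nabla U=(RU)U$ on $\R^d$, $d\ge2$, where $R$ is a homogeneous singular integral operator and the incompressible velocity $u$ is recovered from $U$ by a law of Biot--Savart type. Bianchini and Elgindi proved blow-up for the scalar equation without transport, and left open the advective problem and the matrix problem. We prove that in the scalar case every $R\ne0$ produces a finite time singularity from smooth compactly supported data, whatever the velocity law is. If $R$ is not skew-adjoint, the singularity survives viscosity and hyperviscosity of any order. For vector and matrix unknowns we obtain blow-up, with transport and dissipation, for an open and dense set of even operators $R$. This remains true within the trace-free class, where the determinant carries no information.
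\end{abstract}

\section{Introduction}

The competition between vortex stretching and transport lies at the center of the regularity theory of incompressible flows. Constantin, Lax and Majda \cite{CLM} isolated the first effect in the 1D equation $\omega_t=\omega H\omega$, whose solutions blow up. Transport can change this picture. Its stabilizing role has been studied for the De Gregorio model \cite{DG,JSS,LLR} and for a 3D model \cite{HL}. Blow-up in the presence of transport has been proved for particular equations, by arguments adapted to their structure, see e.g. \cite{EJ,CHH,El} and the recent constructions for the 3D Euler equations \cite{ABC,Zh}.

Without transport there is a general theory. Bianchini and Elgindi \cite{BE} applied Jensen's inequality to a weighted integral of $\log|\omega|$ and showed that the scalar equation $\omega_t=\omega R\omega$ has smooth localized singular solutions for essentially any linear operator $R$. Their results cover $R=R_1R_2$, which had been proposed by Kiselev, the vortex stretching equation of \cite{Mi}, and a model of complex fluids from \cite{CS}. In the last section of \cite{BE} they pose two problems. One is to add a transport term, in the scalar, vector or matrix setting. The other is the matrix equation $A_t=R(A)A$ when the determinant is conserved, so that no scalar reduction through $\det A$ is available. Both lead to the system
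\begin{equation}\label{eq}
\p_tU+u\cdot\nabla U+\nu(-\Delta)^\sigma U=(RU)U,\qquad u=KU,\qquad \nabla\cdot u=0,
\end{equation}
where $R$ has order $0$ and $K$ has order $-1$. We are not aware of an earlier blow-up theorem for \eqref{eq} with general $R$ and $K$.

In this paper, we settle the inviscid scalar problem for all homogeneous $R$ and $K$ with smooth symbols: a singularity forms as soon as $R\neq0$. No relation between $R$ and $K$ is assumed, and the transport may be arbitrarily strong. We also solve the vector and matrix problems for generic even $R$, and we allow dissipation of any order.

Our starting point is that a plane wave does not feel its own incompressible velocity. Plane waves have infinite energy, however, and blow-up of such solutions says little by itself, as the 2D Euler equations show \cite{CISY}. We localize a singular plane wave to a sheet whose thickness shrinks faster than its width. Anisotropic localization of a lower dimensional singularity was carried out for the semilinear heat equation in \cite{MRS}, see also \cite{CGM}. Flat profiles go back to \cite{BK}, and they were used to overcome dissipation in \cite{OP}. We close the argument with a finite dimensional shooting, as in \cite{MZ,MRRS}.

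Three points are specific to \eqref{eq}. The first is that transport does not disappear in the thin limit. The sheet induces a normal velocity of critical size, which we absorb by bending the profile. The second is a family of arbitrarily flat rational profiles for $f_t=af^2+bfHf$ with $a\ne0$. The third concerns skew-adjoint $R$. Here the profile is not integrable across the sheet, and we control the normal velocity through a cancellation at low frequencies.

We state our results in Section 2 and derive them from three propositions in Section 3. The profiles are constructed in Section 4. Sections 5 and 6 contain the stability estimates. The multiplier estimates and the local theory are proved in Section 7.

\section{Main Results}

Let $d\ge2$, $\nu\ge0$, let $\sigma$ be a positive integer, and let $U(x,t)\in\R^N$. We assume throughout that $R$ and $K$ are Fourier multipliers with symbols
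\[
m(\xi):\mathbb C^N\to\mathbb C^{N\times N},\qquad \kappa(\xi):\mathbb C^N\to\mathbb C^d,
\]
which are smooth for $\xi\ne0$, homogeneous of degree $0$ and $-1$ respectively, and satisfy
\[
m(-\xi)=\overline{m(\xi)},\qquad \kappa(-\xi)=\overline{\kappa(\xi)},\qquad \xi\cdot\kappa(\xi)=0 .
\]
The matrix equation, with right hand side $(RA)A$ and $A\in\R^{N\times N}$, is a special case with $N^2$ components. We write $x=(x_1,x')$ and $\la z\ra=(1+|z|^2)^{1/2}$. We first record the local theory.

\begin{thm}\label{thm-local}
For $U_0\in C_c^\infty(\R^d)$, \eqref{eq} has a unique maximal solution such that $\la x_1\ra^pU\in C^1([0,T^*);H^j)$ for all $p,j\ge0$. If $T^*<\infty$, then $\|\la x_1\ra^{1/4}U(t)\|_{H^{d+2}}$ is unbounded. In these norms the solution depends continuously on $U_0$ ranging over a finite dimensional affine subspace of $C_c^\infty$. If $\nu=0$, then $U(t)$ has compact support.
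\end{thm}

We say that \eqref{eq} \emph{blows up} if there is $U_0\in C_c^\infty(\R^d)$ with $T^*<\infty$ and
\begin{equation}\label{rate}
\lim_{t\to T^*}(T^*-t)\|U(t)\|_{L^\infty}\in(0,\infty).
\end{equation}
Our main result concerns the scalar equation.

\begin{thm}\label{thm-scalar}
Let $N=1$ and let $K$ be arbitrary.

(A) If $\nu=0$ and $R\ne0$, then \eqref{eq} blows up.

(B) If $R$ is not skew-adjoint, then \eqref{eq} blows up for every $\nu\ge0$ and every $\sigma$.
\end{thm}

For instance, with the 2D Biot--Savart law, the equation $\omega_t+u\cdot\nabla\omega=\omega R\omega$ is globally regular if and only if $R=0$. Likewise $\omega_t+u\cdot\nabla\omega=a\,\omega R_1R_2\omega+\nu\Delta\omega$ blows up for all $a\ne0$ and $\nu\ge0$.

Next, we give an algebraic criterion for systems.

\begin{thm}\label{thm-system}
Suppose that $m(n)$ is real for some unit vector $n$, and that
\begin{equation}\label{idem}
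(m(n)E)E=E\qquad\text{for some }E\in\R^N\setminus\{0\}.
\end{equation}
Then \eqref{eq} blows up for every $K$, every $\nu\ge0$ and every $\sigma$.
\end{thm}

Even symbols are real, and for them the criterion is almost always met.

\begin{thm}\label{thm-generic}
Let $N\ge2$ and fix a unit vector $n$. Consider the vector equation or the matrix equation with an even symbol $m$, taking values either in all matrices or in trace-free matrices. In each of these four classes, \eqref{eq} blows up for all $K,\nu,\sigma$ whenever $m(n)$ lies outside a proper algebraic subset. In particular, it blows up for a set of symbols which contains an open dense set in the uniform norm.
\end{thm}

If $\nu=0$ and $RU$ is trace-free, then along particle paths $U=FU_0$, where $F_t=(RU)F$ and $\det F\equiv1$. Theorem \ref{thm-generic} thus gives blow-up of a matrix with constant determinant. All our solutions are asymptotically self-similar with two length scales, see \eqref{var} and \eqref{boot}.

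\begin{rem}
Systems need some hypothesis. If $\nu=0$ and $RU$ is antisymmetric, then $|U|$ is transported and the argument of \cite{BKM} gives global regularity. The 3D Euler equations are also exceptional, since for them $(m(n)E)E=(E\cdot n)\,E\times n$ is orthogonal to $E$. We make no claim about exceptional systems, about skew-adjoint scalar $R$ with $\nu>0$, or about data of a prescribed sign.
\end{rem}

\section{Finite Time Singularity}

In this section we reduce the blow-up theorems to three propositions. After a rotation, we are in one of two cases.

\medskip\noindent
{\bf Case I.} Either $N=1$ and $\operatorname{Re}m(e_1)\ne0$, or Theorem \ref{thm-system} applies with $n=e_1$. We fix an integer $k\ge4d+2\sigma$ and put $\gamma_1=\frac1{2k}$, $\gamma_2=\frac1{2k+2}$.

\medskip\noindent
{\bf Case II.} $N=1$, $\nu=0$, $m$ is odd, and $m(e_1)=i\mu\neq0$. We put $\gamma_1=1$, $\gamma_2=\frac1{8d}$ and $\sigma=1$.

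\medskip
Let $\Gamma=\operatorname{diag}(\gamma_1,\gamma_2,\dots,\gamma_2)$, $|\gamma|=\operatorname{tr}\Gamma$, and $\gamma\cdot\beta=\gamma_1\beta_1+\gamma_2|\beta'|$ for a multi-index $\beta$. Then $|\gamma|<\frac18$ in Case I and $|\gamma|<\frac98$ in Case II. For a large $s_0$ we set $T=e^{-s_0}$ and
\begin{equation}\label{var}
T-t=e^{-s},\qquad y=e^{s\Gamma}(x-x_*(t)),\qquad U(x,t)=e^sW(y,s).
\end{equation}
Here $x_*=0$ in Case I, and $x_*$ is the particle path starting at the origin in Case II. The aspect ratio of the sheet is $\eta=e^{-(\gamma_1-\gamma_2)s}$. Write $\zeta_\eta=(\zeta_1,\eta\zeta')$, $D_\eta=(D_1,\eta D')$ with $D=-i\nabla$, $\Delta_\eta=\p_1^2+\eta^2\Delta'$, and
\[
R_\eta=m(D_\eta),\qquad b_\eta[g]=(b_{\eta,1}[g],b'_\eta[g])=\big(\kappa_1(D_\eta)g,\ \eta\kappa'(D_\eta)g\big).
\]
Then \eqref{eq} becomes
\begin{equation}\label{res}
\p_sW+W+\Gamma y\cdot\nabla W+\nu e^{-(1-2\sigma\gamma_1)s}(-\Delta_\eta)^\sigma W=(R_\eta W)W-b\cdot\nabla W,
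\end{equation}
where $b=b_\eta[W]$ in Case I and $b=b_\eta[W]-b_\eta[W](0)$ in Case II. In both cases $\nabla\cdot b=0$. The limiting operators are $R_0=m(D_1,0)$, $b_0'=0$ and
\[
b_{0,1}[g]=\kappa_0(D')\int_\R g\,dy_1,\qquad \kappa_0(\zeta')=\frac1{2\pi}\int_\R\kappa_1(r,\zeta')\,dr .
\]
We put $B_\eta(V,W)=(R_\eta V)W-b_\eta[V]\cdot\nabla W$.

Let $\|\cdot\|$ be the $L^2$ norm, $\rho=\la y_1\ra^{3/4}$, and let $\nabla^j$ be the full tensor of derivatives of order $j$. Define
\[
|g|_j=\|\rho\nabla^jg\|,\qquad \|g\|_{X^j}^2=\sum_{i\le j}|g|_i^2,\qquad \|g\|_{Y^j}=\sum_{i\le j}\|\la y_1\ra^{1/4}\nabla^ig\|,
\]
and let $(\cdot,\cdot)_j$ be the bilinear form of $|\cdot|_j$. Constants $C$, $c>0$ and implicit constants never depend on $s$, $s_0$ or $\eta$. The following lemma is proved in Section 7.

\begin{lem}\label{lem-mult}
For $0\le\eta\le1$, with $\eta>0$ in \eqref{m3}, we have
\begin{align}
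\|R_\eta g\|+\|\nabla b_\eta'[g]\|&\lesssim\|g\|,\label{m1}\\
\sup_{y_1}\|b_{\eta,1}[g]\|_{L^2_{y'}}&\lesssim\|\rho g\|,\label{m2}\\
\|\kappa(D_\eta)g\|_{L^\infty}&\lesssim\eta^{-1/3}\|g\|_{Y^d},\label{m3}\\
\|(R_\eta-R_0)g\|_{L^\infty}&\lesssim\eta^{1/2}\|g\|_{H^d},\label{m4}\\
|b_{\eta,1}[g]-b_{0,1}[g]|(y)&\lesssim\eta^{1/8}\la y_1\ra^{1/8}\|g\|_{X^d}.\label{m5}
\end{align}
\end{lem}

In particular $\|b_\eta'[g]\|_{L^\infty}\lesssim\eta^{2/3}\|g\|_{Y^d}$ and $\|b_\eta[g]\|_{L^\infty}\lesssim\|g\|_{X^d}$. Let $q=1+|y'|^{1/\gamma_2}$, which is a polynomial.

\begin{prop}\label{prop-profile}
In Case I there is a smooth $\bW\not\equiv0$ such that $|\p^\alpha\bW|\le C_\alpha\la y\ra^{-k}$ for all $\alpha$, and
\[
\bW+\Gamma y\cdot\nabla\bW=B_0(\bW,\bW),\qquad \sup_{0\le\eta\le1}\|\nabla'b_{\eta,1}[\bW]\|_{L^\infty}\le\frac{\gamma_2}4 .
\]
In Case II the function $\bW=\dfrac{2y_1}{\mu(q^2+y_1^2)}$ solves $\bW+\Gamma y\cdot\nabla\bW=(R_0\bW)\bW$.
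\end{prop}

Let $J$ be a large even integer. We define
\begin{align*}
&\text{Case I:}&&\cX=X^J,&&\cL w=-w-\Gamma y\cdot\nabla w+B_0(\bW,w)+B_0(w,\bW),\\
&\text{Case II:}&&\cX=H^J,&&\cL w=-w-\Gamma y\cdot\nabla w+(R_0\bW)w+(R_0w)\bW .
\end{align*}

\begin{prop}\label{prop-linear}
For large $J$, $\cL$ generates a strongly continuous semigroup on $\cX$. There are $\delta_0>0$ and a finite rank projection $\Pi$, commuting with the semigroup, such that the eigenvalues of $\cL$ on $\Pi\cX$ have nonnegative real part and $\|e^{s\cL}(1-\Pi)\|_{\cX\to\cX}\le Ce^{-\delta_0s}$.
\end{prop}

By density we can fix a finite dimensional space $\cV\subset C_c^\infty$ which $\Pi$ maps isomorphically onto $\Pi\cX$. In Case II we take $\cV\subset\p_1C_c^\infty$, which is possible because this set is dense in $H^J$. Let $\chi\in C_c^\infty$ be radial and equal to $1$ near the origin. Our initial data are
\begin{equation}\label{data}
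W(y,s_0)=\chi(y/\ell)\bW(y)+\varphi(y),\qquad \ell=\eta(s_0)^{-\frac1{8d+8}},\qquad\varphi\in\cV .
\end{equation}
The decay of $\bW$ gives $\|(1-\chi(\cdot/\ell))\bW\|_\cX\le Ce^{-cs_0}$. We write $w=W-\bW$, and we define $F$ by $\p_sw=\cL w+F$.

\begin{prop}\label{prop-nonlinear}
For large $J$ there is $\varepsilon_1\in(0,1)$ with the following property. Let $s_0$ be large and $\|\varphi\|_\cX\le\varepsilon_1$. Suppose that the solution exists and satisfies $\|w\|_\cX\le\varepsilon_1$ on $[s_0,s_1)$. Then, on this interval,
\[
\|W\|_{Y^{d+2}}\le C,\qquad \|F\|_\cX\le C\big(\|w\|_\cX^{3/2}+e^{-cs}\big).
\]
\end{prop}

\noindent
{\bf Proof of Theorems \ref{thm-scalar} and \ref{thm-system}.}
A scalar $R$ is skew-adjoint exactly when $\operatorname{Re}m\equiv0$, that is, when $m$ is odd. So Cases I and II cover both theorems.

Fix $0<\delta\le\frac12\min(\delta_0,c)$. By the Jordan normal form, $\Pi\cX$ has an inner product such that $(\cL p,p)_*\ge-\frac\delta2|p|_*^2$. For each $p$ in the ball $|p|_*\le e^{-\delta s_0}$ there is a unique $\varphi\in\cV$ with $\Pi w(s_0)=p$. It depends continuously on $p$, and $\|\varphi\|_\cX+\|w(s_0)\|_\cX\le Ce^{-\delta s_0}$. Let $[s_0,s^*(p))$ be the largest interval on which the solution exists and
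\begin{equation}\label{boot}
|\Pi w(s)|_*\le e^{-\delta s},\qquad \|(1-\Pi)w(s)\|_\cX\le C_1e^{-\delta s}.
\end{equation}
If $s_0$ is large, Proposition \ref{prop-nonlinear} gives $\|F\|_\cX\le C(C_1)e^{-3\delta s/2}$ there. Duhamel's formula then yields
\[
\|(1-\Pi)w(s)\|_\cX\le\big(C+C(C_1)e^{-\delta s_0/2}\big)e^{-\delta s}\le\tfrac12C_1e^{-\delta s},
\]
if we choose first $C_1$ and then $s_0$ large.

Suppose that $s^*(p)<\infty$. By Theorem \ref{thm-local} and the bound in $Y^{d+2}$, the solution continues beyond $s^*$. Hence $|\Pi w(s^*)|_*=e^{-\delta s^*}$. At any time at which \eqref{boot} holds with equality in its first part, we have
\[
\frac d{ds}\big(e^{2\delta s}|\Pi w|_*^2\big)\ge\delta-C(C_1)e^{-\delta s/2}>0 .
\]
So the exit is transversal, and $s^*=s_0$ on the boundary of the ball. If $s^*(p)$ were finite for every $p$, then $s^*$ would be continuous, and $p\mapsto e^{\delta(s^*-s_0)}\Pi w(s^*)$ would retract the ball onto its boundary. This is impossible. (If $\Pi=0$, no exit can occur.)

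Thus \eqref{boot} holds for all $s\ge s_0$ for some $p$. The corresponding $U_0$ is smooth and compactly supported, $U$ is smooth on $[0,T)$, and $(T-t)\|U(t)\|_{L^\infty}\to\|\bW\|_{L^\infty}>0$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{thm-generic}.}
For the vector equation let $Q(v)=(m(n)v)v$. For the matrix equation let $Q(v)=(m(n)(ve_1^T))v$. If $Q(v)=v\ne0$, then $E=v$, respectively $E=ve_1^T$, satisfies \eqref{idem}.

We recall the argument of Kaplan and Yorke \cite{KY}. Suppose that $Q$ has no nontrivial real zero. The map $Q/|Q|$ of the unit sphere is even, so it has even degree and is not homotopic to the identity. Hence $Q(v)=\lambda v$ for some $v\ne0$ and $\lambda\neq0$, and $v/\lambda$ is a fixed point of $Q$.

It therefore suffices that the resultant of the components of $Q$ be nonzero. The resultant is a nonzero polynomial on the space of quadratic maps, as the example $Q(v)=(v_1^2,\dots,v_N^2)$ shows. It remains to see that the linear map $m(n)\mapsto Q$ is onto in each class. Write a given quadratic map as $L(v)v$ with $L$ linear, and define $a\in\R^N$ by $(N-1)\,a\cdot v=\operatorname{tr}L(v)$. Then $L(v)-(a\cdot v)I+va^T$ is trace-free and gives the same quadratic map. \hfill$\Box$

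\section{Construction of the Profiles}

This section contains the proof of Proposition \ref{prop-profile}. We begin with the planar equation
\begin{equation}\label{planar}
P+\gamma_1zP'=(R_0P)P,\qquad z\in\R .
\end{equation}
Under \eqref{idem}, $R_0$ is the constant $m(e_1)$ and $P=E/(1+z^{2k})$ is a solution. In Case II we use the profile of the model of \cite{CLM}, namely $P=2z/(\mu(1+z^2))$, for which $R_0P=2/(1+z^2)$. In the remaining case we look for a sum of simple poles. Pole solutions of the model of \cite{CLM} were used in \cite{Sch}.

\begin{lem}\label{lem-poles}
Let $N=1$, $\operatorname{Re}m(e_1)\ne0$ and $\gamma_1=\frac1{2k}$. Then \eqref{planar} has a solution $P=1/\mathcal P$, where $\mathcal P$ is a real polynomial of degree $2k$ without real zeros.
\end{lem}

\begin{proof}
We claim that for every $|\theta|<\pi/2$ there are distinct points $p_1,\dots,p_k$ in the open lower half plane such that
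\begin{equation}\label{mom}
\operatorname{Re}\Big(e^{i\theta}\sum_{j=1}^kp_j^{\,r}\Big)=0,\qquad r=1,\dots,2k-1 .
\end{equation}
For $\theta=0$ we take the roots of $z^{2k}=-1$ in that half plane.

Consider any solution $p\neq0$ of \eqref{mom} with all $p_j$ in the closed lower half plane. Every atom of the measure $\sum_j(e^{i\theta}\delta_{p_j}+e^{-i\theta}\delta_{\bar p_j})$ has mass with positive real part. So its restriction to $\mathbb C\setminus\{0\}$ is nonzero, and its moments of order $1,\dots,2k-1$ vanish. By Vandermonde's determinant it has at least $2k$ atoms. Hence the points $p_j,\bar p_j$ are all distinct, and none of them is real. Normalizing $\sum|p_j|^2=1$, we see that the set of admissible $\theta$ is closed in $(-\pi/2,\pi/2)$.

At a solution, the differentials of the functions in \eqref{mom} for $r=1,\dots,2k$ are linearly independent, again by Vandermonde's determinant. The implicit function theorem shows that the set of admissible $\theta$ is open. This proves the claim.

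Let $a=-\gamma_1/m(e_1)$, and choose $\theta$ with $a\in e^{i\theta}\R$. For real $z$ put
\[
G(z)=\sum_j\frac{p_j}{z-p_j},\qquad P=aG+\overline{aG}.
\]
Since $G$ has only positive frequencies, $R_0P=-\gamma_1(G+\overline G)$. By \eqref{mom}, $P=O(z^{-2k})$ at infinity. So $P$ is a nonzero constant multiple of $\prod_j|z-p_j|^{-2}$, and $zP'/P=-2k-G-\overline G$. As $2k\gamma_1=1$, this is \eqref{planar}.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{prop-profile}.}
Let $W_0=q^{-1}P(z)$ with $z=y_1q^{-\gamma_1}$. Since $\Gamma y\cdot\nabla q=q-1$, we have
\[
W_0+\Gamma y\cdot\nabla W_0=q^{-2}(P+\gamma_1zP')=(R_0W_0)W_0 .
\]
This settles Case II. In Case I we have
\begin{equation}\label{W0}
|\p_1^i\p_{y'}^{\beta'}W_0|\lesssim q^{-i\gamma_1}(q+y_1^{2k})^{-1},\qquad q^{\gamma_1}\gtrsim\la y'\ra .
\end{equation}
Thus $\bar b=b_{0,1}[W_0]$ belongs to $H^j(\R^{d-1})$ for all $j$. We solve
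\begin{equation}\label{heq}
\gamma_2y'\cdot\nabla h-\gamma_1h=\bar b .
\end{equation}
With $\lambda=\gamma_1/\gamma_2\in(1,2)$, a solution is
\[
h(y')=-\frac{\bar b(0)}{\gamma_1}+\frac{\nabla\bar b(0)\cdot y'}{\gamma_2-\gamma_1}+\frac1{\gamma_2}\int_0^1\frac{\bar b(ry')-\bar b(0)-r\nabla\bar b(0)\cdot y'}{r^{\lambda+1}}\,dr .
\]
It is smooth, $|h|\lesssim\la y'\ra^2$, and every derivative of $h$ is $O(\la y'\ra)$.

Put $W_1(y)=W_0(y_1-h(y'),y')$. This shift commutes with $R_0$ and does not change the integral in $y_1$, so $b_{0,1}[W_1]=\bar b$. By \eqref{heq},
\[
W_1+\Gamma y\cdot\nabla W_1=(R_0W_1)W_1+(\gamma_1h-\gamma_2y'\cdot\nabla h)\p_1W_1=B_0(W_1,W_1).
\]
When we differentiate $W_1$, each factor containing $h$ comes with one derivative $\p_1$ of $W_0$. So \eqref{W0} gives $|\p^\alpha W_1|\lesssim\la(y_1-h,y')\ra^{-2k}\lesssim\la y\ra^{-k}$.

Finally, $\bW(y)=W_1(y_1/\varepsilon,y')$ solves the same equation for each $\varepsilon\in(0,1)$. By \eqref{m2} and the Sobolev inequality in $y'$,
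\[
\|\nabla'b_{\eta,1}[\bW]\|_{L^\infty}\lesssim\sum_{|\beta'|\le d+1}\|\rho\,\p_{y'}^{\beta'}\bW\|\lesssim\varepsilon^{1/2}.
\]
We fix $\varepsilon$ small. \hfill$\Box$

\section{Linear and Nonlinear Estimates}

We now prove Proposition \ref{prop-linear}, and Proposition \ref{prop-nonlinear} in Case I. Define
\[
a_j(W)=\sum_{|\beta|\le j}\big(\|\rho\,\p^\beta W\|_{L^\infty}+\|\p^\beta W\|+\|\rho\,\p_1\p^\beta W\|\big)\lesssim\|W\|_{X^{j+d}} .
\]
For $\beta\ne0$ and $0\le\eta\le1$ we have
\begin{equation}\label{prod}
\|\rho B_\eta(\p^\beta V,W)\|\le C\big(\|\rho\,\p^\beta V\|+|V|_{|\beta|-1}\big)a_d(W),
\end{equation}
with $C$ independent of $\beta$. Indeed, $R_\eta\p^\beta V$ and $b'_\eta[\p^\beta V]$ are estimated in $L^2$ by \eqref{m1}. The remaining factor $b_{\eta,1}[\p^\beta V]$ is estimated in $L^\infty_{y_1}L^2_{y'}$ by \eqref{m2}, and it multiplies $\rho\,\p_1W\in L^2_{y_1}L^\infty_{y'}$. If $\eta=0$, then \eqref{prod} holds without the term $|V|_{|\beta|-1}$, also for $\beta=0$. By the Leibniz rule, using $L^\infty$ bounds on the coefficients when $|\beta|\le j/2$ and \eqref{prod} otherwise,
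\begin{equation}\label{prod2}
\|B_\eta(V,W)\|_{X^j}\le C_j\|V\|_{X^j}\|W\|_{X^{j+1}},\qquad j\ge4d .
\end{equation}

Since $|\nabla^i\rho|\lesssim\rho$, the usual interpolation inequalities hold for the norms $|\cdot|_j$. We shall use two more facts. For $\varrho=\la y_1\ra^p$ with $p\ge0$,
\begin{align}
-\int\varrho^2g\cdot(\Gamma y\cdot\nabla g)&\le\big(\tfrac12|\gamma|+p\gamma_1\big)\|\varrho g\|^2,\label{dil}\\
-\int\varrho^2g\cdot(-\Delta_\eta)^\sigma g&\le C\|\varrho g\|^2.\label{gar}
\end{align}
The first is an integration by parts. The second is G{\aa}rding's inequality for $\varrho(-\Delta_\eta)^\sigma\varrho^{-1}$. It is uniform in $\eta$, because a dilation in $y'$ reduces it to $\eta=1$.

\medskip\noindent
{\bf Proof of Proposition \ref{prop-linear}.}
Consider Case I. The flow of $\Gamma y+\bar be_1$, where $\bar b=b_{0,1}[\bW]$, induces a strongly continuous group on $X^J$ with core $C_c^\infty$. The rest of $\cL$ is bounded on $X^J$. So $\cL$ generates a semigroup.

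The functions $R_0\bW$ and $\bar b\,\p_1\rho/\rho$ tend to zero at infinity. The norm of the map $w\mapsto\mathbf 1_{|y|>r}B_0(w,\bW)$ on $X^0$ tends to zero as $r\to\infty$, by the proof of \eqref{prod}. Together with \eqref{dil}, this gives, for some $r$,
\[
(\cL w,w)_0\le-\tfrac14|w|_0^2+C\|w\|_{L^2(|y|\le r)}^2 .
\]
Commuting $\nabla^J$ with $\Gamma y\cdot\nabla$ gives a damping of at least $J\gamma_2$. The terms with exactly one derivative on $\bar b$ contribute at most $J\|\nabla\bar b\|_{L^\infty}|w|_J^2\le\frac14J\gamma_2|w|_J^2$. The other terms of top order have coefficients independent of $J$, by \eqref{prod}. Hence for large $J$,
\[
(\cL w,w)_J\le\big(C-\tfrac34J\gamma_2\big)|w|_J^2+C_J\|w\|_{X^{J-1}}|w|_J\le-|w|_J^2+C_J|w|_0^2 .
\]
For large $A$, the equivalent inner product $[\cdot,\cdot]=(\cdot,\cdot)_J+A(\cdot,\cdot)_0$ therefore satisfies
\[
[\cL w,w]\le-\tfrac18[w,w]+C\|w\|_{L^2(|y|\le r)}^2 .
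\]
The last term equals $[\mathcal Kw,w]$ for a compact operator $\mathcal K$, and $\cL-\mathcal K$ generates an exponentially decaying semigroup. A compact perturbation of such a generator generates a quasi-compact semigroup. Its spectrum in $\{\operatorname{Re}\lambda\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace \cite[Section V.3]{EN}. We let $\Pi$ be the projection onto these eigenvalues.

In Case II the same proof applies with $\rho=1$ and without the terms containing $b_0$. Here we use $1-\frac12|\gamma|>\frac14$. \hfill$\Box$

\medskip
From now on $M=J+2\sigma+2$. The next lemma holds in both cases.

\begin{lem}\label{lem-top}
For each $A$ there is $M_0(A)$ with the following property. Let $M\ge M_0(A)$, and let $W$ solve \eqref{res} on $[s_0,s_1)$ with
\begin{gather*}
a_d(W)+\|b\|_{L^\infty}\le A,\qquad \|\nabla b\|_{L^\infty}\le\gamma_2/2,\\
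a_{M/2+d}(W)+\|b\|_{C^{M/2}}+|W|_{M/2}\le A'.
\end{gather*}
Then $|W(s)|_M\le|W(s_0)|_M+C(M,A')$.
\end{lem}

\begin{proof}
Apply $\p^\alpha$ with $|\alpha|=M$ to \eqref{res}, and pair with $\rho^2\p^\alpha W$. The linear terms contribute at most $(C-M\gamma_2)|W|_M^2$, by \eqref{dil} and \eqref{gar}. In the nonlinear terms, let $\p^\beta$ fall on the coefficients $R_\eta W$ and $b$.

Since $\nabla\cdot b=0$, the terms with $\beta=0$ contribute at most $CA|W|_M^2$. The transport terms with $|\beta|=1$ contribute at most $M\|\nabla b\|_{L^\infty}|W|_M^2$. By \eqref{prod}, the terms with $\beta=\alpha$ contribute at most $CA|W|_M^2+C_MA|W|_{M-1}|W|_M$.

All other terms are bounded by $C(M,A')|W|_M\sum_{M/2\le i<M}|W|_i$. To see this, estimate the coefficients in $L^\infty$ if $|\beta|\le M/2$, and use \eqref{prod} if $|\beta|>M/2$. Interpolating between $|W|_{M/2}$ and $|W|_M$, we get
\[
\frac12\frac d{ds}|W|_M^2\le\big(C+CA-\tfrac12M\gamma_2\big)|W|_M^2+C(M,A'),
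\]
where $C$ does not depend on $M$. The lemma follows.
\end{proof}

\noindent
{\bf Proof of Proposition \ref{prop-nonlinear} in Case I.}
We have $a_d(W)+\|b\|_{L^\infty}\lesssim\|\bW\|_{X^{2d}}+1$, a bound independent of $J$. Since $\p_1b_1=-\nabla'\cdot b'$, Proposition \ref{prop-profile} and Lemma \ref{lem-mult} give
\[
\|\nabla b\|_{L^\infty}\le\tfrac14\gamma_2+C(\varepsilon_1+\eta^{2/3})\le\tfrac12\gamma_2 .
\]
For large $J$ we have $J\ge M/2+2d$, so $\|W\|_{X^J}$ controls $A'$. The data \eqref{data} are bounded in $X^M$. Lemma \ref{lem-top} now yields $\|W\|_{X^M}\le C$.

We also need a stronger weight. By \eqref{m4},
\begin{equation}\label{far}
|R_\eta W|\le|R_0\bW|+C(\varepsilon_1+\eta^{1/2}),
\end{equation}
and $R_0\bW\to0$ at infinity. Thus $|R_\eta W|+2|b_1\p_1\rho|/\rho\le\frac14$ for large $|y_1|$. Pairing \eqref{res} with $\rho^4W$, and using \eqref{dil}, \eqref{gar} and $\frac12|\gamma|+\frac32\gamma_1<\frac14$, we obtain for large $s_0$
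\[
\frac12\frac d{ds}\|\rho^2W\|^2\le-\frac14\|\rho^2W\|^2+C .
\]
So $\|\rho^2W\|\le C$. An integration by parts gives $\|\rho^{3/2}\nabla W\|^2\lesssim\|\rho^2W\|\,\|W\|_{X^2}\le C$.

Now write
\[
F=B_0(w,w)+\mathcal E-\nu e^{-(1-\sigma/k)s}(-\Delta_\eta)^\sigma W,\qquad \mathcal E=(B_\eta-B_0)(W,W).
\]
The last term of $F$ is $O(e^{-s/2})$ in $X^J$. By \eqref{prod2} and interpolation,
\[
\|B_0(w,w)\|_{X^J}\lesssim\|w\|_{X^J}^{3/2}\|w\|_{X^{J+2}}^{1/2}\lesssim\|w\|_{X^J}^{3/2}.
\]
By \eqref{m3}--\eqref{m5} and the bound on $\rho^{3/2}\nabla W$, we have $|\mathcal E|_0\lesssim\eta^{1/8}$. By \eqref{prod2}, $\|\mathcal E\|_{X^{M-1}}\le C$. Since $J<M-1$, interpolation gives $\|\mathcal E\|_{X^J}\lesssim e^{-cs}$. \hfill$\Box$

\section{The Skew-Adjoint Case}

Here we prove Proposition \ref{prop-nonlinear} in Case II. Now $\rho\bW\notin L^2$, and \eqref{m2} controls only the high derivatives of $b_1$. Let $\Theta=(q^2+y_1^2)^{1/2}$. Then
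\[
\la y\ra+|\nabla\Theta|\lesssim\Theta,\qquad \Gamma y\cdot\nabla\Theta\le\Theta,\qquad |\p^\beta\bW|\lesssim\Theta^{-1-\gamma\cdot\beta},\qquad\Theta^{-5/8}\in L^2,
\]
the last because $|\gamma|<\frac54$. Put $i_0=M/2+d+1$. We take $J$ so large that $i_0+d\le J$ and $M/2\ge8d$. For a small $\varepsilon_2=\varepsilon_2(M)$, we work on an interval starting at $s_0$ on which
\begin{equation}\label{aux}
\|b\|_{C^{i_0}}\le\varepsilon_2 .
\end{equation}
This assumption is removed in Step 3.

\medskip\noindent
{\bf Step 1. Decay of low derivatives.} We claim that for $|\beta|\le i_0$,
\begin{equation}\label{decay}
\|\Theta^{7/8}\p^\beta W\|_{L^\infty}\le C_{|\beta|},\qquad\text{and}\qquad \|\rho\,\p^\beta W\|\le C_{|\beta|}\ \text{ if }\gamma\cdot\beta\ge1,
\end{equation}
where $C_i$ depends on $i$ but not on $M$. Both bounds hold at $s_0$ if $\varepsilon_1$ is small, and both norms are finite because $W$ has compact support. The function $G=\p^\beta W$ satisfies
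\begin{gather*}
\p_sG+(\Gamma y+b)\cdot\nabla G+(1+\gamma\cdot\beta-R_\eta W)G=S,\\
S=\sum_{0<\alpha\le\beta}\binom\beta\alpha\big((\p^\alpha R_\eta W)\,\p^{\beta-\alpha}W-\p^\alpha b\cdot\nabla\p^{\beta-\alpha}W\big).
\end{gather*}
For $i\le i_0$, the norms $\|W\|_{C^i}$ and $\|R_\eta W\|_{C^i}$ are bounded by a multiple of $\|\bW\|_{H^{i+d}}+1$. By \eqref{far}, $|R_\eta W|\le\frac1{32}$ outside a fixed ball. Let $A_i=\max_{|\beta|=i}\|\Theta^{7/8}\p^\beta W\|_{L^\infty}$. Outside that ball we have, along the characteristics and for $|\beta|=i$,
\[
\frac d{ds}\big(\Theta^{7/8}|G|\big)\le-\frac1{16}\Theta^{7/8}|G|+C_i\Big(\varepsilon_2A_i+\sum_{j<i}A_j\Big).
\]
Inside the ball $\Theta^{7/8}|G|$ is bounded. The first part of \eqref{decay} follows by induction on $i$.

For the second part, pair the equation with $\rho^2G$. By \eqref{dil}, the linear terms have a coefficient of at most $-2+\frac12|\gamma|+\frac34<-\frac12$. The term $b\cdot\nabla G$ contributes at most $\varepsilon_2\|\rho G\|^2$. The terms containing $R_\eta W$ or $\p^\alpha b'$ are bounded in $X^0$: we estimate these factors in $L^2$ by \eqref{m1}, and the other factor by the first part of \eqref{decay}. What remains is $\p^\alpha b_1\,\p_1\p^{\beta-\alpha}W$. Since $\gamma_1=1$, it is $\varepsilon_2$ times a derivative of the kind being estimated, of order at most $|\beta|$. Summing over $|\beta|\le i$ with $\gamma\cdot\beta\ge1$, we obtain \eqref{decay}.

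\medskip\noindent
{\bf Step 2. High derivatives.} By \eqref{decay} and \eqref{aux}, the hypotheses of Lemma \ref{lem-top} hold with $A$ independent of $M$. The norms $|W(s_0)|_i$ are bounded for $M/2\le i\le M$. So for large $M$,
\begin{equation}\label{high}
\|W\|_{H^M}+\|W\|_{Y^{2d+1}}+\sum_{M/2\le i\le M}|W|_i+\|\nabla^{M-d}b\|_{L^\infty}\le C .
\end{equation}
Here the bound in $Y^{2d+1}$ comes from \eqref{decay}, and the bound on $b$ from \eqref{m2} and \eqref{m3}.

\medskip\noindent
{\bf Step 3. The normal velocity.} Let $v=\kappa(D_\eta)W$, so that $b_1=v_1-v_1(0)$, and let
\[
I_a(s)=\int|\zeta'|^a|\hat v_1(\zeta,s)|\,d\zeta,\qquad a=0,1 .
\]
Since $\gamma_1=1$, we have $I_a=e^{-a\gamma_2s}\int|\xi'|^a|\hat u_1(\xi,t)|\,d\xi$. We differentiate this expression using $\p_tu=K\big(URU-\nabla\cdot(uU)\big)$, and return to the rescaled variables. This gives
\[
I_a'+a\gamma_2I_a\le\int|\zeta'|^a|\kappa_1(\zeta_\eta)|\Big(|\widehat{WR_\eta W}|+|\zeta_\eta|\,|\widehat{vW}|\Big)d\zeta .
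\]
Because $m$ is odd, symmetrization shows that
\[
\widehat{WR_\eta W}(\zeta)=\frac1{2(2\pi)^d}\int\big(m(\theta_\eta)-m(\theta_\eta-\zeta_\eta)\big)\hat W(\theta)\hat W(\zeta-\theta)\,d\theta .
\]
The difference of symbols is $O(\min(1,|\zeta_\eta|/|\theta_\eta|))$, hence $O(|\zeta_\eta|^{1/4}|\theta_1|^{-1/4})$. By the Cauchy--Schwarz inequality and Hardy's inequality \eqref{hardy},
\[
|\widehat{WR_\eta W}(\zeta)|\lesssim|\zeta_\eta|^{1/4}\la\zeta\ra^{-d-1}\|W\|_{Y^{d+1}}^2 .
\]
The bound \eqref{k1} on $\kappa_1$ gives
\begin{equation}\label{kint}
\int|\kappa_1(\zeta_\eta)||\zeta_\eta|^{1/4}d\zeta_1\lesssim(\eta|\zeta'|)^{1/4},\qquad \big\|\,|\zeta_\eta|\kappa_1(\zeta_\eta)\big\|_{L^2_{\zeta_1}}\lesssim(\eta|\zeta'|)^{1/2}.
\end{equation}
Moreover $\|vW\|_{H^{d+1}}\lesssim\eta^{-1/3}$ by \eqref{m3} and \eqref{high}. Therefore
\[
I_a'+a\gamma_2I_a\lesssim\eta^{1/4}+\eta^{1/2}\|vW\|_{H^{d+1}}\lesssim\eta^{1/6}.
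\]

The data \eqref{data} have zero integral in $y_1$, because $\bW$ is odd in $y_1$ and $\varphi\in\p_1C_c^\infty$. Hence
\[
|\hat W(\zeta,s_0)|\lesssim\ell^{d+1}|\zeta_1|^{1/4}\la\zeta'\ra^{-d-1},
\]
and \eqref{kint} gives $I_a(s_0)\lesssim\ell^{d+1}\eta(s_0)^{1/4}=\eta(s_0)^{1/8}$. It follows that $I_0\lesssim e^{-cs_0}$ and $I_1\lesssim e^{-cs}$. We also have $\|b'\|_{C^1}\lesssim\eta^{2/3}$ and $\p_1b_1=-\nabla'\cdot b'$. Thus
\begin{equation}\label{bsmall}
\|b\|_{L^\infty}\lesssim e^{-cs_0},\qquad\|\nabla b\|_{L^\infty}\lesssim e^{-cs}.
\end{equation}

Since $i_0<M-d$, interpolation between \eqref{bsmall} and \eqref{high} gives $\|b\|_{C^{i_0}}\le\varepsilon_2/2$ for large $s_0$. At $s=s_0$ the bounds \eqref{high} and \eqref{bsmall} follow directly from \eqref{data}. By continuity, \eqref{aux} and all the estimates above hold on the whole interval $[s_0,s_1)$.

\medskip\noindent
{\bf Step 4. The error term.} We have
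\[
F=(R_0w)w+\mathcal E,\qquad \mathcal E=\big((R_\eta-R_0)W\big)W-b\cdot\nabla W,
\]
and $\|(R_0w)w\|_{H^J}\lesssim\|w\|_{H^J}^2$. Since $b(0)=0$, \eqref{bsmall} gives $|b(y)|\lesssim e^{-cs}|y|^{1/4}$, with a smaller $c$. By \eqref{decay}, $|b\cdot\nabla W|\lesssim e^{-cs}\Theta^{-5/8}$. Together with \eqref{m4}, this shows that $\|\mathcal E\|\lesssim e^{-cs}$.

On the other hand, $\|\mathcal E\|_{H^{M-1}}\le C$. Indeed, in the Leibniz expansion of $b\cdot\nabla W$ we use \eqref{aux} when at most $M/2$ derivatives fall on $b$. Otherwise we use the proof of \eqref{prod}, together with \eqref{decay} and \eqref{high}. Interpolation gives $\|\mathcal E\|_{H^J}\lesssim e^{-cs}$, and Proposition \ref{prop-nonlinear} is proved. \hfill$\Box$

\section{Multiplier Estimates and Local Well-Posedness}

\noindent
{\bf Proof of Lemma \ref{lem-mult}.}
We have $|\kappa(\xi)|\lesssim|\xi|^{-1}$. In the region $|\xi_1|\ge|\xi'|$ we use $\kappa_1=-\xi'\cdot\kappa'/\xi_1$, and obtain for all $\xi\neq 0$
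\begin{equation}\label{k1}
|\kappa_1(\xi)|\lesssim|\xi'|\,|\xi|^{-2}.
\end{equation}
The symbols $m(\zeta_\eta)$ and $\eta\zeta\otimes\kappa'(\zeta_\eta)$ are uniformly bounded, which gives \eqref{m1}.

Let $\tilde g$ be the Fourier transform of $g$ in $y'$. The substitution $\zeta_1=\eta r$ gives
\[
\widetilde{b_{\eta,1}[g]}(y_1,\zeta')=\frac1{2\pi}\iint\kappa_1(r,\zeta')\,e^{i\eta r(y_1-z)}\,\tilde g(z,\zeta')\,dz\,dr ,
\]
and this formula is also valid for $\eta=0$. By \eqref{k1},
\[
\int|\kappa_1(r,\zeta')|\,dr\lesssim1,\qquad\int|\kappa_1(r,\zeta')||r|^{1/8}dr\lesssim|\zeta'|^{1/8}.
\]
Since $\rho^{-1}\in L^2(\R)$, the first bound gives \eqref{m2}. For \eqref{m5} we use the second bound, the inequality $|e^{i\eta r(y_1-z)}-1|\lesssim(\eta|r|\la y_1\ra\la z\ra)^{1/8}$, and the fact that $\la z\ra^{1/8-3/4}\in L^2(\R)$.

For \eqref{m3} we use Hardy's inequality in one variable,
\begin{equation}\label{hardy}
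\big\||\zeta_1|^{-1/4}\hat g\big\|\lesssim\big\||y_1|^{1/4}g\big\|.
\end{equation}
Since $|\zeta_\eta|^{-1}\le\eta^{-1/3}|\zeta_1|^{-2/3}|\zeta'|^{-1/3}$, we get
\[
\int|\kappa(\zeta_\eta)\hat g|\,d\zeta\lesssim\eta^{-1/3}\big\|\la\zeta\ra^d|\zeta_1|^{-1/4}\hat g\big\|\,\big\|\la\zeta\ra^{-d}|\zeta_1|^{-5/12}|\zeta'|^{-1/3}\big\|\lesssim\eta^{-1/3}\|g\|_{Y^d}.
\]
Finally, $|m(\zeta_\eta)-m(\zeta_1,0)|\lesssim\min(1,\eta|\zeta'|/|\zeta_1|)$, whose norm in $L^2_{\zeta_1}$ is $O((\eta|\zeta'|)^{1/2})$. The Cauchy--Schwarz inequality gives \eqref{m4}. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{thm-local}.}
By \eqref{m3} with $\eta=1$, and by Plancherel's theorem,
\[
\|u\|_{L^\infty}\lesssim\|U\|_{Y^d},\qquad\|\nabla u\|_{H^j}+\|RU\|_{H^j}\lesssim\|U\|_{H^j}.
\]
The standard commutator and product estimates, together with \eqref{gar}, give for $j\ge4d$ and $p\ge0$
\begin{align*}
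\frac d{dt}\|U\|_{H^j}&\lesssim\|U\|_{H^{d+2}}\|U\|_{H^j},\\
\frac d{dt}\|\la x_1\ra^pU\|_{H^j}&\lesssim\big(1+\|U\|_{Y^d}+\|U\|_{H^j}\big)\|\la x_1\ra^pU\|_{H^j}.
\end{align*}
In the second estimate the weight is always placed on the factor which does not contain $R$ or $K$. The difference of two solutions satisfies a linear estimate in $Y^d$.

The usual iteration scheme \cite[Chapter 3]{MB} then gives existence and uniqueness in $Y^{4d}$. The two displayed estimates give persistence of regularity and decay, and the continuation criterion. Continuous dependence follows from the estimate in $Y^d$ by interpolation. If $\nu=0$, the support of $U$ is carried by the bounded velocity $u$, so it remains compact. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the three-dimensional Euler equations, arXiv:2611.26772.

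\bibitem{BKM} J. T. Beale, T. Kato and A. Majda, Remarks on the breakdown of smooth solutions for the 3-D Euler equations, Comm. Math. Phys. 94 (1984).

\bibitem{BE} R. Bianchini and T. M. Elgindi, Finite-time singularity formation for scalar stretching equations, arXiv:2407.16450.

\bibitem{BK} J. Bricmont and A. Kupiainen, Universality in blow-up for nonlinear heat equations, Nonlinearity 7 (1994).

\bibitem{CHH} J. Chen, T. Y. Hou and D. Huang, On the finite time blowup of the De Gregorio model for the 3D Euler equations, Comm. Pure Appl. Math. 74 (2021).

\bibitem{CISY} S. Childress, G. R. Ierley, E. A. Spiegel and W. R. Young, Blow-up of unsteady two-dimensional Euler and Navier--Stokes solutions having stagnation-point form, J. Fluid Mech. 203 (1989).

\bibitem{CGM} C. Collot, T.-E. Ghoul and N. Masmoudi, Singularity formation for Burgers equation with transverse viscosity, arXiv:1803.07826.

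\bibitem{CLM} P. Constantin, P. D. Lax and A. Majda, A simple one-dimensional model for the three-dimensional vorticity equation, Comm. Pure Appl. Math. 38 (1985).

\bibitem{CS} P. Constantin and W. Sun, Remarks on Oldroyd-B and related complex fluid models, Commun. Math. Sci. 10 (2012).

\bibitem{DG} S. De Gregorio, On a one-dimensional model for the three-dimensional vorticity equation, J. Stat. Phys. 59 (1990).

\bibitem{El} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Ann. of Math. 194 (2021).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, On the effects of advection and vortex stretching, arXiv:1701.04050.

\bibitem{EN} K.-J. Engel and R. Nagel, One-Parameter Semigroups for Linear Evolution Equations, Springer, 2000.

\bibitem{HL} T. Y. Hou and Z. Lei, On the stabilizing effect of convection in three-dimensional incompressible flows, Comm. Pure Appl. Math. 62 (2009).

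\bibitem{JSS} H. Jia, S. Stewart and V. \v Sver\'ak, On the De Gregorio modification of the Constantin--Lax--Majda model, arXiv:1710.02737.

\bibitem{KY} J. L. Kaplan and J. A. Yorke, Nonassociative, real algebras and quadratic differential equations, Nonlinear Anal. 3 (1979).

\bibitem{LLR} Z. Lei, J. Liu and X. Ren, On the Constantin--Lax--Majda model with convection, arXiv:1811.09754.

\bibitem{MB} A. J. Majda and A. L. Bertozzi, Vorticity and Incompressible Flow, Cambridge University Press, 2002.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On blow up for the energy super critical defocusing nonlinear Schr\"odinger equations, Invent. Math. 227 (2022).

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, On strongly anisotropic type I blow up, arXiv:1709.04939.

\bibitem{MZ} F. Merle and H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J. 86 (1997).

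\bibitem{Mi} E. Miller, Finite-time blowup for the inviscid vortex stretching equation, Nonlinearity 36 (2023).

\bibitem{OP} S.-J. Oh and F. Pasqualotto, Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation, arXiv:2107.07172.

\bibitem{Sch} S. Schochet, Explicit solutions of the viscous model vorticity equation, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Zh} F. Zheng, Finite-time blowup of the Euler equation without forcing, arXiv:2610.02509.

\end{thebibliography}

\end{document}
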